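# One-time interpolation inequalities with critical potentials, $C^1$ boundaries and observation sets of dimension greater than $N-1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hölder interpolation inequality at one time, with cost $e^{C/t}$, for $\partial_t-\operatorname{div}(A(x)\nabla)+b(x)$ in a bounded domain of $\mathbb R^N$, $N\ge3$. The matrix $A$ is Lipschitz, $b\in L^{N/2}$, and the observation set is any Borel set of Hausdorff dimension greater than $N-1$. Each of these three hypotheses is sharp in its scale. The boundary may be $C^1$, or Lipschitz with small constant, and may carry Neumann, Dirichlet, Robin or mixed conditions.

## 1. Introduction

### 1.1. Known results

Let $\Omega\subset\mathbb R^N$, $N\ge 3$, be a bounded domain, and let
$$\partial_tu-\operatorname{div}(A(x)\nabla u)+b(x)u=0,\qquad u(0)=u_0 .$$
Yu and Zhang [YZ, Theorem 1.1] proved that, for some $\sigma\in(0,1)$,
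$$\|u(t)\|_{L^2(\Omega)}\le Ce^{C(T^2+1)/t}\|u(t)\|_{L^2(\omega)}^{\sigma}\|u_0\|_{L^2(\Omega)}^{1-\sigma},\qquad 0<t<T. \tag{1}$$
They assume a $C^{1,1}$ boundary, the Neumann condition, Lipschitz $A$, open $\omega$, and either $b\in L^p$ with $p>N$ or $|b|\le C/|x|$.

Estimates like (1) follow from spectral inequalities for sums of eigenfunctions [AEWZ]. The strongest results of either kind known to us are as follows.

* **Lipschitz coefficients.** Burq and Moyano [BM] treat $b=0$ in $W^{2,\infty}$ domains, with Dirichlet or Neumann conditions. Using the work of Logunov and Malinnikova [LM], they allow sets $\omega$ of dimension greater than $N-c$, for some small $c>0$. Le Balc'h and Martin [LBM] add bounded potentials; see also [Z].
* **Dimension of $\omega$.** Green, Le Balc'h, Martin and Orsoni [GLMO] reach the sharp threshold $\dim\omega>N-1$ for the Dirichlet Laplacian in locally star-shaped Lipschitz domains. Their method needs analytic coefficients, as does the logarithmic refinement [X]. The related elliptic question of [LM] was answered for harmonic functions in [FG].
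* **Singular potentials.** Le Balc'h and Thabouti [LBT, Theorem 2.6] allow Lipschitz $A$ and $b\in L^p$ with $p>(N+1)/2$, for open $\omega$, a $C^{1,1}$ boundary and the Dirichlet condition. They ask whether sets of positive measure in space or time can be used. For solutions of $\Delta u=bu$ with $b\in L^p$, $p>N/2$, propagation of smallness from sets of positive measure is proved in [MZ].
* **Time-dependent potentials.** See [BP, DWZ] for the Neumann problem with open $\omega$. See [WZ] for the Dirichlet Laplacian with bounded potentials and observation sets of positive measure.

### 1.2. Setting and results

All data are real. Call $\Omega$ *$\delta$-flat* if every boundary point has a neighbourhood in which, after a rigid motion, $\Omega$ coincides with $\{x_N>\phi(x_1,\dots,x_{N-1})\}$ for a $\delta$-Lipschitz function $\phi$. A $C^1$ domain is $\delta$-flat for every $\delta>0$.

Assume that $\Omega$ is bounded, connected and Lipschitz, and that:

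* $A$ is symmetric and Lipschitz on $\overline\Omega$, with $\Lambda^{-1}I\le A\le\Lambda I$;
* $b\in L^{N/2}(\Omega)$ and $\beta\in L^{N-1}(\partial\Omega)$;
* $\mathcal V=\{v\in H^1(\Omega):v=0\text{ a.e. on }\partial_D\}$, where $\partial_D\subset\partial\Omega$ is any Borel set, possibly empty.

By the Sobolev and trace inequalities, there is $r_0>0$ such that
$$\int_\Omega|b|v^2+\int_{\partial\Omega}|\beta|v^2\le\frac12\int_\Omega A\nabla v\cdot\nabla v \tag{2}$$
whenever $v\in H^1(\Omega)$ vanishes outside a ball of radius $r_0$. A partition of unity $\sum\chi_i^2=1$ gives (2) for all $v$, with an extra term $C\|v\|_{L^2}^2$. Hence the form
$$\int_\Omega(A\nabla v\cdot\nabla v+bv^2)+\int_{\partial\Omega}\beta v^2,\qquad v\in\mathcal V,$$
defines a self-adjoint operator $\mathcal H$ with compact resolvent. Let $e_j$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Put $\gamma=\max(0,-\lambda_1)$ and $u(t)=e^{-t\mathcal H}u_0$.

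We observe through a Borel probability measure $\mu$ on $\Omega$ such that
$$\mu(\{z:|z-x|<r\})\le\Gamma r^s\quad\text{for all }x,r,\qquad\text{where } N-1<s\le N. \tag{3}$$
Functions in $H^1$ are given their Lebesgue values. These exist outside a set of dimension at most $N-2$, hence $\mu$-a.e.

**Theorem A.** *There is $c_N>0$ such that the following holds if $\Omega$ is $(c_N/\Lambda)$-flat. For all $s$ and $\Gamma$ there is $C$ such that every $\mu$ satisfying (3) has these two properties.*

*(a) For $\lambda\ge0$ and $f\in\operatorname{span}\{e_j:\lambda_j\le\lambda\}$,*
$$\|f\|_{L^2(\Omega)}\le Ce^{C\sqrt\lambda}\,\|f\|_{L^1(\mu)}.$$

*(b) For every $\sigma\in(0,1)$, $t>0$ and $u_0\in L^2(\Omega)$,*
$$\|u(t)\|_{L^2(\Omega)}\le C\exp\Big(\gamma t+\frac{C}{(1-\sigma)t}\Big)\|u(t)\|_{L^1(\mu)}^{\sigma}\|u_0\|_{L^2(\Omega)}^{1-\sigma}.$$

By Frostman's lemma, every Borel set $\omega\subset\Omega$ of dimension greater than $N-1$ carries such a measure. If $|\omega|>0$, one can take $d\mu=\mathbf 1_\omega dx/|\omega|$, and then $C$ depends on $\omega$ only through $|\omega|$.

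The constant $C$ and an upper bound for $\gamma$ depend on $b,\beta$ only through the rate at which their $L^{N/2}$ and $L^{N-1}$ norms on small balls tend to zero. This rate is uniform in both classes of potentials in [YZ]. Since $t\le T^2/t$, part (b) contains (1).

**Corollary B.** *Under the same hypotheses, let $E\subset(0,T)$ and $\mathcal D\subset\Omega\times(0,T)$ have positive Lebesgue measure. Then, with constants independent of $u_0$,*
$$\|u(T)\|_{L^2}\le C_E\int_E\|u(t)\|_{L^1(\mu)}\,dt,\qquad \|u(T)\|_{L^2}\le C_{\mathcal D}\iint_{\mathcal D}|u|\,dx\,dt .$$
*For $E=(0,T)$ one can take $C_E=Ce^{\gamma T+C/T}$.*

### 1.3. What is new

Theorem A makes three improvements at once.

1. It reaches $\dim\omega>N-1$ without analyticity. To our knowledge this is new even for smooth $A$ and $b=0$.
2. It lowers the exponent of the potential from $p>(N+1)/2$ to the endpoint $p=N/2$. Together with Corollary B, it answers the two questions of [LBT] mentioned above.
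3. It replaces $C^{1,1}$ boundaries by $C^1$ boundaries, for all the boundary conditions above. To our knowledge this is new even for the Neumann Laplacian and open $\omega$.

The hypotheses on $\mu$, $b$ and $A$ are sharp. The theorem fails for $s=N-1$, as shown by an eigenfunction of a ball that is odd in $x_1$. There are nonzero compactly supported solutions of $\Delta v=bv$ with $b\in L^p$, for any $p<N/2$ [KT2]. There are also compactly supported eigenfunctions with $b=0$ and $A$ Hölder continuous of every order below one [F]. The rate $\sqrt\lambda$ is optimal [JL].

We do not treat arbitrary Lipschitz domains or time-dependent coefficients, and our constants are not explicit.

### 1.4. Notation

As in [JL], we add a variable. Write $X=(x,y)\in\mathbb R^{N+1}$ and identify $x$ with $(x,0)$. Balls in $\mathbb R^{N+1}$ are denoted by $B(X,r)$, with $B_r=B(0,r)$. Balls in $\mathbb R^N$ are denoted by $B'$. Put $\|U\|_E=\|U\|_{L^2(E)}$ and
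$$\mathcal A=\operatorname{diag}(A(x),1),\qquad \mathcal L=\operatorname{div}(\mathcal A\nabla)-b(x).$$
A *solution* is an $H^1$ weak solution of $\mathcal LU=0$.

We call $\mathcal L$ *$\delta$-small* on an open set if, on its projection to $\mathbb R^N$,
$$|A-I|\le\delta,\qquad|\nabla A|\le\delta,\qquad\|b\|_{L^{N/2}}\le\delta .$$
This property is preserved by the rescalings $X\mapsto X_0+rX$ with $r\le1$. For any $\delta>0$, any $(x_0,y_0)\in\overline\Omega\times\mathbb R$ and any rotation $O$, the *normalizing map*
$$(x,y)\mapsto(x_0+rA(x_0)^{1/2}Ox,\ y_0+ry) \tag{4}$$
with $r$ small turns $\mathcal L$ into an operator of the same form. The new operator is $\delta$-small on the part of $B_4$ that is mapped into $\Omega\times\mathbb R$.

We also need a trace estimate. Let $\mu$ satisfy (3) on a half-open cube $Q$, and let $\mathbb E_j$ denote averaging over its dyadic subcubes of generation $j$. On each such subcube $Q'$, Poincaré's inequality gives
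$$|\mathbb E_{j+1}g-\mathbb E_jg|^2\le C2^{j(N-2)}\int_{Q'}|\nabla g|^2.$$
Integrating against $\mu$ and summing over generations, we obtain
$$\|g-\mathbb E_jg\|_{L^2(\mu)}\le C\,\Gamma^{1/2}2^{-j/2}\|\nabla g\|_{L^2(Q)}. \tag{5}$$
By Sobolev extension, $\|g\|_{L^1(\mu)}\le C\|g\|_{H^1(\Omega)}$ in the setting of Theorem A.

## 2. A weighted maximum principle

Where $\nabla\Phi\neq0$, define
$$\mathfrak h\Phi=\frac{\nabla^2\Phi\,\nabla\Phi\cdot\nabla\Phi}{|\nabla\Phi|^2}+\lambda_{\min}(\nabla^2\Phi).$$
Positivity of $\mathfrak h\Phi$ is a form of Hörmander's subellipticity condition.

Put $q=2N/(N-2)$ and $q'=2N/(N+2)$. We use the uniform Sobolev inequality of Kenig, Ruiz and Sogge [KRS]:
$$\|v\|_{L^q(\mathbb R^N)}\le C_N\|(\Delta+a\cdot\nabla+z)v\|_{L^{q'}(\mathbb R^N)} \tag{6}$$
for all Schwartz functions $v$, all $a\in\mathbb C^N$ and all $z\in\mathbb C$.

The first lemma works at the scale where Lipschitz coefficients can be frozen, an idea used in [W, KT1].

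**Lemma 1.** *There is $C_0=C_0(N)\ge1$, and for every $H$ there is $\delta=\delta(N,H)>0$, with the following property. Let $\Phi=\zeta\cdot X+\frac12\Sigma X\cdot X$, with $\Sigma$ symmetric, and suppose*
$$\tau:=|\zeta|\ge1/\delta,\qquad|\Sigma|\le H,\qquad\mathfrak h\Phi(0)\ge M,\qquad C_0\le M\le H.$$
*Suppose $A(0)=I$, and suppose $|\nabla A|\le1/\tau$ and $\|b\|_{L^{N/2}}\le\delta$ on $B_2'$. Then every solution in $B_2$ satisfies*
$$\|e^\Phi U\|_{B_1}\le C_0M^{-1/2}\|e^\Phi U\|_{B_2}.$$

*Proof.* Constants $C$ depend only on $N$, and $\tau$ is large in terms of $H$. Define
$$\|w\|_+^2=\tau\|w\|_2^2+\tau^{-1}\|\nabla w\|_2^2,$$
and let $\|\cdot\|_-$ be the dual norm on $H^{-1}(\mathbb R^{N+1})$. Then $\|g\|_-\le\tau^{-1/2}\|g\|_2$ and $\|\operatorname{div}G\|_-\le\tau^{1/2}\|G\|_2$.

Let $Y=L^q_xL^2_y$ and $Y'=L^{q'}_xL^2_y$. Minkowski's and Sobolev's inequalities give $\|w\|_Y\le C\|\nabla w\|_2$. Since $b$ does not depend on $y$, we have $\|bw\|_{Y'}\le\delta\|w\|_Y$ for $w$ supported in $B_2$. Put
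$$P=e^\Phi\Delta e^{-\Phi}=P_s+P_a,\qquad P_s=\Delta+|\nabla\Phi|^2,\qquad P_a=-2\nabla\Phi\cdot\nabla-\Delta\Phi.$$

*Step 1. For $w\in H^1$ supported in $B_3$,*
$$\|w\|_+\le CM^{-1/2}\|Pw\|_-. \tag{7}$$

For $v\in C_c^\infty(B_4)$, integration by parts gives
$$\|Pv\|_2^2=\|P_sv\|_2^2+\|P_av\|_2^2+4\int\Sigma\nabla v\cdot\nabla v+4\int(\Sigma\nabla\Phi\cdot\nabla\Phi)v^2 .$$
We use $\Sigma\nabla v\cdot\nabla v\ge\lambda_{\min}(\Sigma)|\nabla v|^2$, the identity $\|\nabla v\|_2^2=\int|\nabla\Phi|^2v^2-\langle P_sv,v\rangle$, and $\nabla\Phi=\zeta+O(H)$. They yield
$$\|Pv\|_2^2\ge(4M\tau^2-CH^2\tau)\|v\|_2^2\ge M\tau^2\|v\|_2^2. \tag{8}$$

Pairing $Pw$ with $w$ gives $\|\nabla w\|_2^2\le4\tau^2\|w\|_2^2+\|Pw\|_-\|w\|_+$. Therefore
$$\|w\|_+\le3\tau^{1/2}\|w\|_2+\tau^{-1}\|Pw\|_-.$$
Let $J$ be convolution with a standard mollifier of radius $1/(6\tau)$. Since $\|w-Jw\|_2\le\tau^{-1/2}\|w\|_+/6$, we get
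$$\|w\|_+\le6\tau^{1/2}\|Jw\|_2+2\tau^{-1}\|Pw\|_-.$$
On $B_4$, the Lipschitz constants of $\nabla\Phi$ and $|\nabla\Phi|^2$ are at most $H$ and $CH\tau$. Hence
$$\|PJw\|_2\le\|JPw\|_2+\|[P,J]w\|_2\le C\tau^{1/2}\|Pw\|_-+CH\tau^{-1/2}\|w\|_+ .$$
Apply (8) to $Jw$ and absorb the last term. This proves (7).

*Step 2. A parametrix.* The operator $P_0=\Delta-2\zeta\cdot\nabla+\tau^2$ has symbol
$$p(\Xi)=\tau^2-|\Xi|^2-2i\zeta\cdot\Xi,\qquad\Xi=(\xi,\eta).$$
Averaging over a disc in $\mathbb C$, define the Fourier multipliers
$$\mathcal G=\frac1{\pi\tau^2}\int_{|z|<\tau}\frac{d^2z}{p+z}=\frac{\bar p}{\max(|p|,\tau)^2},\qquad\mathcal R=1-p\,\mathcal G=\Big(1-\frac{|p|^2}{\tau^2}\Big)_+ .$$
We claim that
$$\begin{gathered}\|\mathcal Gg\|_Y\le C\|g\|_{Y'},\qquad\|\mathcal Gg\|_Y\le C\|g\|_-,\qquad\|\mathcal Rg\|_Y\le C\|g\|_+,\\ \|\mathcal Gg\|_++\|\mathcal Rg\|_-\le C\|g\|_{Y'}.\end{gathered} \tag{9}$$

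Let $p_1\le2\le p_2$. By Plancherel's theorem in $y$ and Minkowski's inequality, a multiplier bound $L_x^{p_1}\to L_x^{p_2}$ that is uniform in $\eta$ implies the bound $L_x^{p_1}L^2_y\to L_x^{p_2}L^2_y$.

Fix $\eta$ and a Schwartz function $g(x)$. For a.e. $z$ we have $\hat g/(p+z)\in L^1$ and $\operatorname{Im}(p+z)\not\equiv0$. Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. Apply (6) to the Schwartz function with Fourier transform
$$\big(1-\chi(\varepsilon^{-1}\operatorname{Im}(p+z))\big)\,\frac{\hat g}{p+z}.$$
Since $\operatorname{Im}(p+z)$ is affine in $\xi$, the cutoff is an $L^{q'}$ multiplier with a uniform bound. Letting $\varepsilon\to0$ and averaging in $z$ proves the first bound in (9).

Next, apply (6) to $\operatorname{Im}\langle(-\Delta_x-E-i\lambda)^{-1}g,g\rangle$, where $E\in\mathbb R$ and $\lambda>0$. It gives
$$\int_{||\xi|^2-E|\le\lambda}|\hat g|^2\le C\lambda\|g\|_{q'}^2.$$
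By duality, a multiplier bounded by $1$ and supported in $\{|p|\le\lambda\}$ maps $L^2$ to $Y$ with norm at most $C\lambda^{1/2}$. Taking $\lambda=\tau$ gives the third bound.

Summing over $\lambda=2^k\tau$, $k\ge0$, gives $\|\mathcal Gg\|_Y\le C\tau^{-1/2}\|g\|_2$. This proves the second bound at frequencies $|\Xi|\le2\tau$. At higher frequencies $|p|\ge\frac34|\Xi|^2$, and Sobolev's inequality applies. The last line of (9) follows by duality, because the same estimates hold for the conjugate symbols.

*Step 3. The potential.* For $v$ supported in $B_3$ we have $\|(P-P_0)v\|_-\le CH\|v\|_+$. Let $w\in H^1$ be supported in $B_2$, and put $g=(P-b)w$. The identity $w=\mathcal GP_0w+\mathcal Rw$ and (9) give
$$\|w\|_Y\le C(\|g\|_-+\|bw\|_{Y'}+H\|w\|_+).$$
For small $\delta$, it follows that
$$\|bw\|_{Y'}\le C\delta(\|g\|_-+H\|w\|_+). \tag{10}$$

Let $v=\chi_1\mathcal G(bw)$, where $\chi_1\in C_c^\infty(B_3)$ equals $1$ on $B_2$. Then
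$$Pv-bw=-\chi_1\mathcal R(bw)+[P_0,\chi_1]\mathcal G(bw)+(P-P_0)v.$$
So (9) gives $\|v\|_++\|Pv-bw\|_-\le CH\|bw\|_{Y'}$. Applying (7) to $w-v$, we get
$$\|w\|_+\le CM^{-1/2}\|g\|_-+CH\|bw\|_{Y'}.$$
If $\delta H^2$ is small, this and (10) yield $\|w\|_+\le CM^{-1/2}\|(P-b)w\|_-$.

*Step 4. The leading coefficients.* We have
$$e^\Phi\mathcal Le^{-\Phi}-(P-b)=(\nabla-\nabla\Phi)\cdot(\mathcal A-I)(\nabla-\nabla\Phi).$$
Since $|\mathcal A-I|\le C/\tau$, this operator has norm at most $C$ from $\|\cdot\|_+$ to $\|\cdot\|_-$ on functions supported in $B_2$. For $C_0$ large it can be absorbed, and
$$\|w\|_+\le CM^{-1/2}\|e^\Phi\mathcal Le^{-\Phi}w\|_-.$$
Take $w=e^\Phi\chi U$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Then
$$\mathcal L(\chi U)=2\operatorname{div}(U\mathcal A\nabla\chi)-U\operatorname{div}(\mathcal A\nabla\chi),$$
so $\|e^\Phi\mathcal L(\chi U)\|_-\le C\tau^{1/2}\|e^\Phi U\|_{B_2}$. Since $\|w\|_+\ge\tau^{1/2}\|e^\Phi U\|_{B_1}$, the lemma follows. ∎

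**Proposition 2.** *There is $M=M(N)$, and for each $H\ge M$ there is $\delta_0=\delta_0(N,H)>0$, with the following property. Let $K$ be compact, let $\ell:K\to(0,1]$ be $\frac1{10}$-Lipschitz, and put $K^*=\bigcup_{X\in K}B(X,3\ell(X))$. Suppose $\mathcal L$ is $\delta_0$-small on $K^*$, and $\Phi\in C^3(K^*)$ satisfies at each $X\in K$*
$$\ell|\nabla\Phi|\ge\frac1{\delta_0},\quad\ell^2(|\nabla\Phi|+|\nabla^2\Phi|)\le H,\quad\ell^2\,\mathfrak h\Phi\ge M,\quad\ell^3\sup_{B(X,3\ell)}|\nabla^3\Phi|\le1. \tag{11}$$
*Then every solution in $K^*$ satisfies $\|e^\Phi U\|_K\le\|e^\Phi U\|_{K^*\setminus K}$.*

*Proof.* Fix $X_0\in K$ and use the coordinates $X\mapsto X_0+\ell\mathcal A(X_0)^{1/2}X$, where $\ell=\ell(X_0)$. On $B_2$, the weight differs from its second-order Taylor polynomial by at most a dimensional constant. For small $\delta_0$, Lemma 1 applies to this polynomial minus its constant term, with $M/2$ and $2H$ in place of $M$ and $H$. In particular, the rescaled matrix satisfies $\tau|\nabla A|\le C\delta_0H\le1$. Thus
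$$\|e^\Phi U\|_{B(X_0,\ell/2)}\le C_NM^{-1/2}\|e^\Phi U\|_{B(X_0,3\ell)}.$$

By Vitali's lemma, choose $X_j\in K$ so that the balls $B(X_j,\ell_j/10)$ are disjoint and the balls $B(X_j,\ell_j/2)$ cover $K$. If $B(X_j,3\ell_j)$ meets $B(X_k,3\ell_k)$, then $|\ell_j-\ell_k|\le\frac3{10}(\ell_j+\ell_k)$. These larger balls therefore have overlap bounded in terms of $N$. Summing gives
$$\|e^\Phi U\|_K^2\le C_NM^{-1}\|e^\Phi U\|_{K^*}^2.$$
Choose $M\ge2\max(C_N,C_0)$ and absorb. ∎

We record the case of a fixed weight. Let $\varphi$ be smooth near $K$, with $\nabla\varphi\ne0$ and $\mathfrak h\varphi>0$ on $K$. Take $\Phi=\tau\varphi$ and $\ell^2=M/(\tau\min_K\mathfrak h\varphi)$. If $K_\eta$ is a small open $\eta$-neighbourhood of $K$, we obtain
$$\|e^{\tau\varphi}U\|_K\le\|e^{\tau\varphi}U\|_{K_\eta\setminus K}\qquad\text{for }\tau\ge\tau_0(\varphi,K,\eta), \tag{12}$$
provided $\mathcal L$ is $\delta(\varphi,K)$-small on $K_\eta$.

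This applies to $\varphi=-g(\log\rho)$, where $\rho=|X-X_0|$, $X_0\notin K$ and $g'>0>g''$. Indeed, the Hessian has radial eigenvalue $(g'-g'')/\rho^2$ and tangential eigenvalue $-g'/\rho^2$. Hence $\mathfrak h\varphi=-g''/\rho^2>0$.

**Lemma 3.** *For $\varepsilon\in(0,1]$ there are $\delta,C_\varepsilon>0$ such that, if $r\le1$ and $\mathcal L$ is $\delta$-small on $B(X,2r)$, every solution there satisfies*
$$\|U\|_{B(X,r)}^{2+\varepsilon}\le C_\varepsilon\|U\|_{B(X,r/2)}\|U\|_{B(X,2r)}^{1+\varepsilon}.$$

*Proof.* Rescale to the centre $0$ and $r=1$. Take
$$K=\{\tfrac12\le|X|\le2-\eta\},\qquad\varphi=\frac{|X|^{-\eta}-1}{1-(2-\eta)^{-\eta}}.$$
Then $\varphi\ge0$ on $K\cap B_1$, and $\varphi\le-1$ for $|X|\ge2-\eta$. For small $\eta$ we also have $\varphi\le1+\varepsilon$ on $K_\eta$. So (12) gives
$$\|U\|_{B_1}\le2e^{(1+\varepsilon)\tau}\|U\|_{B_{1/2}}+e^{-\tau}\|U\|_{B_2}\qquad(\tau\ge\tau_0).$$
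If $\|U\|_{B_1}\ne0$, choose $\tau=\tau_0+\log(2\|U\|_{B_2}/\|U\|_{B_1})$. ∎

In particular, for small $\delta$, a nonzero solution in a connected open set vanishes on no ball. Define its doubling index by
$$D(X,r)=\log\frac{\|U\|_{B(X,2r)}}{\|U\|_{B(X,r)}}.$$
With $c_\varepsilon=\max(1,\varepsilon^{-1}\log C_\varepsilon)$, Lemma 3 gives
$$D(X,r/2)+c_\varepsilon\le(1+\varepsilon)\big(D(X,r)+c_\varepsilon\big). \tag{13}$$

## 3. Propagation from sets of dimension greater than $N-1$

Let $Q_0\subset\mathbb R^N$ be the half-open cube with centre $0$ and diameter $1/4$.

**Proposition 4.** *Let $N-1<s\le N$. There is $\delta=\delta(N,s)>0$, and for each $\Gamma$ there are $C$ and $\theta\in(0,1)$, with the following property. Let $\mathcal L$ be $\delta$-small on $B_3$, and let $U$ be a solution there with $U(\cdot,0)=0$. Then every probability measure $\mu$ on $Q_0$ satisfying (3) obeys*
$$\|U\|_{B_{1/2}}\le C\|\partial_yU(\cdot,0)\|_{L^1(\mu)}^\theta\|U\|_{B_3}^{1-\theta}.$$

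The right side is well defined. Indeed, $\mathcal L$ commutes with translations in $y$. Difference quotients and Caccioppoli's inequality therefore bound each $\partial_y^jU$ in $H^1$ on smaller balls by the $L^2$ norm of $U$. In particular $\partial_yU(\cdot,0)\in H^1_{\rm loc}$.

As in [LM], we find small cubes on which the doubling index has dropped. The new ingredient is a dimension bound for limits of $\tau^{-1}\log|U|$.

### 3.1. Limit functions

Let $S:B_2\to[-\infty,\infty)$ be upper semicontinuous. We consider the following property.

> **(MP)** Let $K\subset B_2$ be compact and $X_0\notin K$. Let $g$ be smooth, with $g'\ge0\ge g''$, on an open interval containing the values of $\log|X-X_0|$ on $K$. Then $S(X)-g(\log|X-X_0|)$ attains its maximum over $K$ on $\partial K$.

This property is invariant under similarities, multiplication by positive constants and addition of constants.

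**Lemma 5.** *Suppose $S$ satisfies (MP) and $\max_{\overline B_1}S>-\infty$. For $x\in\mathbb R^N$ with $|x|\le1/4$, the function*
$$h_x(r)=\max_{\overline B(x,r)}S,\qquad0<r<7/4,$$
*is finite, nondecreasing and convex in $\log r$. Let $\nu(x)\ge0$ be the limit, as $r\to0$, of its slope with respect to $\log r$. Then $\{x:\nu(x)>0\}$ has Hausdorff dimension at most $N-1$.*

The quantity $\nu$ is analogous to a Lelong number. The proof strengthens the argument of Logunov's simplex lemma [Lo] so that it applies to points lying in a hyperplane.

*Proof.* Let $r_1<r<r_2$. Let $g$ be affine and nondecreasing, with $g(\log r_i)\ge h_x(r_i)$ for $i=1,2$. Property (MP) on the annulus gives $h_x(r)\le g(\log r)$. This proves convexity. Finiteness follows because $h_x(5/4)>-\infty$.

Fix $\eta\in(0,1)$, and let $R$ be large in terms of $\eta$. Given $\nu_0>0$ and $r_*\in(0,1)$, let $E$ be the set of $z$ for which all slopes of $h_z$ on $(0,r_*]$ lie in $[\nu_0,(1+R^{-2})\nu_0]$.

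*Claim. If $F\subset E$ and $\operatorname{diam}F\le r\le r_*/(3R^2)$, then the convex hull of $F$ contains no closed $N$-dimensional ball of radius $\eta r$.*

Suppose it does. Translate the centre of this ball to $0$ and rescale so that $r=1$. Then $F\subset\overline B_1$. Divide $S$ by $\nu_0$ and add a constant so that $h_0(R^2)=\log R^2$. All error terms below refer to $R\to\infty$ and are uniform in $S$ and $F$.

For $z\in F$ we have $h_z(R^2-1)\le h_0(R^2)$. The slope bounds then give
$$h_z(\rho)\le\log\rho+O(R^{-2}),\qquad0<\rho\le3R^2. \tag{14}$$
Hence
$$h_0(2R^2)\le h_z(2R^2+1)\le\log(2R^2)+O(R^{-2}).$$
By convexity, the slopes of $h_0$ below the radius $R^2$ are at most $1+O(R^{-2})$. So there is $X_*=(x_*,y_*)$ with
$$|X_*|\le R,\qquad S(X_*)\ge\log R-O(R^{-2}\log R). \tag{15}$$
By (14), $|X_*|\ge R-2$. After reflecting in $y$ if necessary, we may assume $y_*\ge0$.

Put
$$a=\eta/2,\qquad\rho=|X-(0,-a)|,\qquad K=\{y\ge0,\ R/2\le\rho\le2R\}.$$
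Then $X_*\in K$. On $K$ we have
$$\log|X|=\log\rho-\frac{ay}{|X|^2}+O(R^{-2}). \tag{16}$$
For $X=(x,y)\in K$, the assumption on the convex hull provides $z\in F$ with $x\cdot z\ge2a|x|$. Using (14), (16) and $y+|x|\ge|X|$, we find
$$\begin{aligned}S(X)&\le\log|X-z|+O(R^{-2})\\&\le\log\rho-\frac{a(y+2|x|)}{|X|^2}+O(R^{-2})\\&\le\log\rho-\frac a\rho-\frac{a|x|}{|X|^2}+O(R^{-2}).\end{aligned} \tag{17}$$

Now define $g$ by
$$g(\log\rho)=\log\rho-\frac a\rho+\frac a{8R}\log^2\frac\rho R .$$
For $R/3<\rho<3R$ we have $g'>0$ and $g''=-a/\rho+a/(4R)<0$.

At each point of $\partial K$, either $|\log(\rho/R)|=\log2$ or $|x|=|X|$. Hence (17) gives
$$S-g(\log\rho)\le-\frac{ca}R+O(R^{-2})\quad\text{on }\partial K,$$
with an absolute constant $c>0$. On the other hand, (15), (16) and $y_*\le|X_*|$ give
$$S-g(\log\rho)\ge-O(R^{-2}\log R)\quad\text{at }X_*.$$
For large $R$ this contradicts (MP). The claim is proved.

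By John's ellipsoid theorem, each set $F$ as in the claim lies in a slab of width $C_N\eta r$. It therefore splits into at most $C_N\eta^{1-N}$ sets of diameter at most $\eta r$. Iterating, we get
$$\dim E\le N-1+\frac{\log C_N}{\log(1/\eta)}.$$
The set $\{\nu>0\}$ is covered by the countably many sets $E$ with rational $\nu_0$ and $r_*$. Let $\eta\to0$. ∎

### 3.2. Two lemmas on cubes

Let $U\not\equiv0$ be as in Proposition 4, with $\delta$ small enough that $U$ vanishes on no ball. Put $f=\partial_yU(\cdot,0)$ and $\alpha=(s+N-1)/2$, so that $N-1<\alpha<s$.

For a dyadic cube $Q\subset Q_0$ of generation $j$ and centre $x_Q$, set
$$r_Q=2^{-j},\qquad\mathcal N(Q)=\sup_{x\in Q}D(x,r_Q),\qquad w(Q)=\mu(Q)\,r_Q^{-\alpha}.$$
Call $Q$ *regular* if $w(Q)>0$ and $w(Q')\le w(Q)$ for every dyadic $Q'\subset Q$. If we rescale a regular cube to $Q_0$ and normalize $\mu|_Q$, we obtain a probability measure satisfying
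$$\mu(B'(x,r))\le C_Nr^\alpha. \tag{18}$$
This bound passes to weak limits. It forces the support to have dimension at least $\alpha$.

**Lemma 6.** *There is $m=m(N,\alpha)\ge2$ with the following property. If $\mathcal L$ is $\frac1m$-small, $Q$ is regular and $\mathcal N(Q)\ge m$, then some dyadic $Q'\subset Q$ satisfies*
$$\mu(Q')\ge\mu(Q)/m,\qquad\mathcal N(Q')\le\mathcal N(Q)/8.$$

*Proof.* Otherwise take a counterexample $(U_k,\mu_k)$ for each large $m=k$. Rescale so that $Q=Q_0$, $\mu_k$ is a probability measure satisfying (18), and $\|U_k\|_{B_2}=1$. Put $\tau_k=\mathcal N_k(Q_0)\ge k$. Then $\|U_k\|_{B_1}\ge e^{-\tau_k}$.

Take all limits in $k$ along a fixed free ultrafilter. Let $\mu$ be the weak limit of $\mu_k$, and define
$$S(X)=\inf_{r>0}\lim_k\tau_k^{-1}\log\|U_k\|_{B(X,r)\cap B_2}\in[-\infty,0].$$
This function is upper semicontinuous on $B_2$. For continuous $\varphi$, compact $F\subset B_2$ and open $G\subset B_2$,
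$$\begin{aligned}\lim_k\tau_k^{-1}\log\|e^{\tau_k\varphi}U_k\|_F&\le\max_F(S+\varphi),\\ \lim_k\tau_k^{-1}\log\|e^{\tau_k\varphi}U_k\|_G&\ge\sup_G(S+\varphi).\end{aligned} \tag{19}$$
The first inequality follows from a finite covering by small balls, and the second by restriction to a small ball. In particular, $\max_{\overline B_1}S\ge-1$.

Let $\varphi=-g(\log|X-X_0|)$ with $g'>0>g''$. Estimate (12) holds for all large $k$, so (19) gives
$$\sup_{\operatorname{int}K}(S+\varphi)\le\max_{\operatorname{dist}(\cdot,\partial K)\le\eta}(S+\varphi).$$
Letting $\eta\to0$ proves (MP) for such $g$. The general case follows by approximating $g(t)$ by $g(t)-\varepsilon e^{-t}$.

Since $\operatorname{supp}\mu$ has dimension greater than $N-1$, Lemma 5 provides $x\in\operatorname{supp}\mu$ with $\nu(x)=0$. Choose $r=2^{-j}\le1/4$ such that
$$h_x(3r)-h_x(r/4)<1/8.$$
Some cube $Q'$ of generation $j$ meeting $B'(x,r/4)$ has $\lim_k\mu_k(Q')>0$. For $z\in Q'$ we have $B(x,r/2)\subset B(z,r)$ and $B(z,2r)\subset B(x,3r)$. By (19),
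$$\lim_k\mathcal N_k(Q')/\tau_k\le h_x(3r)-h_x(r/4)<1/8.$$
So $Q'$ satisfies both conclusions for some large $k$, a contradiction. ∎

**Lemma 7.** *For each $\mathcal N_0$ there are $\delta,c>0$, depending only on $N,\alpha,\mathcal N_0$, with the following property. If $\mathcal L$ is $\delta$-small, $Q$ is regular and $\mathcal N(Q)\le\mathcal N_0$, then*
$$\int_Q|f|\,d\mu\ge c\,\mu(Q)\,r_Q^{-(N+3)/2}\|U\|_{B(x_Q,2r_Q)}.$$

*Proof.* Rescale to $Q=Q_0$. If the lemma fails, there are $\frac1k$-small operators, solutions $U_k$, and probability measures $\mu_k$ satisfying (18), such that
$$\|U_k\|_{B_2}=1,\qquad\|U_k\|_{B_1}\ge e^{-\mathcal N_0},\qquad\|f_k\|_{L^1(\mu_k)}\to0.$$
The functions $\partial_y^jU_k$, $j\le2$, are bounded in $H^1(B_{3/2})$. Along a subsequence, $U_k$ converges in $L^2(B_{3/2})$ to a nonzero harmonic function $U$ with $U(\cdot,0)=0$. The functions $f_k$ are bounded in $H^1(Q_0)$ and converge in $L^2(Q_0)$ to $f=\partial_yU(\cdot,0)$. We may also assume that $\mu_k\to\mu$ weakly.

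By (5),
$$\|f_k-f\|_{L^1(\mu_k)}\le C2^{-j/2}+\|\mathbb E_j(f_k-f)\|_\infty.$$
Let $k\to\infty$ and then $j\to\infty$. We obtain $\int|f|\,d\mu=0$.

Thus the real-analytic function $f$ vanishes on a set of dimension greater than $N-1$, so $f\equiv0$. The harmonic function $U$ then has zero Cauchy data on $\{y=0\}$ and vanishes. This is a contradiction. ∎

### 3.3. Proof of Proposition 4

Take $m$ from Lemma 6 and put $L=(\log_2m)/(s-\alpha)$. Choose $\varepsilon\in(0,1]$ with $(1+\varepsilon)^L\le2$, and set $\mathcal N_0=\max(m,8c_\varepsilon)$. Then choose $\delta$ so that Lemmas 3, 6 and 7 apply. These choices depend only on $N$ and $s$. Write
$$\mathcal N^*=\mathcal N+c_\varepsilon\ge1,\qquad\mathcal M=\mathcal N^*(Q_0).$$

By (3), $w(Q)\le\Gamma r_Q^{s-\alpha}$. So every cube $Q$ of positive measure contains a cube $\widehat Q$ that maximizes $w$ among the dyadic subcubes of $Q$, including $Q$ itself. The cube $\widehat Q$ is regular.

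Put $T_0=\widehat{Q_0}$. As long as $\mathcal N(T_k)>\mathcal N_0$, take $Q'\subset T_k$ from Lemma 6 and put $T_{k+1}=\widehat{Q'}$. Then $w(T_0)\ge1$ and $w(T_{k+1})\ge w(T_k)/m$. If $j_k$ is the generation of $T_k$, it follows that
$$m^{-k}\le w(T_k)\le\Gamma2^{-j_k(s-\alpha)},\qquad\text{so}\qquad j_k\le Lk+C. \tag{20}$$
At each step $\mathcal N^*(Q')\le\mathcal N^*(T_k)/4$, because $\mathcal N(T_k)\ge8c_\varepsilon$. Together with (13), this gives
$$\mathcal N^*(T_k)\le4^{-k}(1+\varepsilon)^{j_k}\mathcal M\le C2^{-k}\mathcal M .$$
The construction therefore stops at some index $n$ with $2^n\le C\mathcal M$.

Let $x$ be the centre of $T_n$. For $j_k\le j\le j_{k+1}$, (13) and (20) give
$$D(x,2^{-j})\le4^{-k}(1+\varepsilon)^{j_{k+1}}\mathcal M\le C2^{-k}\mathcal M.$$
For $j\le j_0\le C$ we have $D(x,2^{-j})\le C\mathcal M$. Summing,
$$\log\frac{\|U\|_{B(x,2)}}{\|U\|_{B(x,2^{-j_n})}}=\sum_{j=0}^{j_n}D(x,2^{-j})\le C\mathcal M\sum_{k\ge0}(k+1)2^{-k}\le C\mathcal M .$$
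By (20), also $\mu(T_n)\ge m^{-n}2^{-\alpha j_n}\ge e^{-C\mathcal M}$. Lemma 7, applied to $T_n$, now yields
$$\|f\|_{L^1(\mu)}\ge e^{-C\mathcal M}\|U\|_{B_{1/2}}.$$
Finally, $\mathcal M\le c_\varepsilon+\log(\|U\|_{B_3}/\|U\|_{B_{1/2}})$. Rearranging proves the proposition. ∎

## 4. Propagation up to the boundary

Flattening a $C^1$ boundary destroys the Lipschitz regularity of $A$, so the reflection arguments of [YZ, BM] are not available. We use the boundary condition only through Caccioppoli's inequality.

In this section write $X=(Z,x_N)$, where $Z=(x_1,\dots,x_{N-1},y)$. Let $\mathbf e$ be the unit vector in the direction $x_N$.

**Proposition 8.** *There are $a,\theta\in(0,1)$, $\delta\in(0,a/32]$ and $C$, depending only on $N$, with the following property. Let $\mathcal O=\{x_N>\phi(Z)\}$, where $\phi$ is $\delta$-Lipschitz and $\phi(0)=0$. Let $\mathcal L$ be $\delta$-small on $\mathcal O\cap B_2$. Let $U$ be a solution there such that*
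$$\|\nabla(\chi U)\|_{\mathcal O\cap B_2}\le3\|U\nabla\chi\|_{\mathcal O\cap B_2} \tag{21}$$
*for every Lipschitz $\chi$ with compact support in $B_2$. Then*
$$\|U\|_{\mathcal O\cap B_{a/16}}\le C\|U\|_{B_2\cap\{x_N>a/8\}}^\theta\|U\|_{\mathcal O\cap B_2}^{1-\theta}.$$

Note that $B_2\cap\{x_N>a/8\}$ is relatively compact in $\mathcal O$.

*Proof.* We choose constants in the order $\kappa,k_0,R,a,\delta$, and then take $\tau\ge\tau_0(N)$.

*Step 1. Regularized distance* (as in [Li]). Let $\Psi(\cdot,r)$ be the mollification of $\phi$ at scale $r$. Then $|\nabla_{Z,r}^k\Psi|\le C\delta r^{1-k}$ for $k=1,2,3$. Define $d>0$ on $\mathcal O$ by $d+\Psi(Z,d)=x_N$. For small $\delta$, we have $d/2\le x_N-\phi(Z)\le2d$, and implicit differentiation gives
$$|\nabla d-\mathbf e|+d|\nabla^2d|+d^2|\nabla^3d|\le C\delta.$$
Extended by zero, $d$ is $2$-Lipschitz.

Put
$$\varphi=e^{x_N}-1-a|Z|^2,\qquad\psi(Z)=\varphi(Z,\phi(Z)),\qquad\Phi=\tau\varphi-\kappa\log(\tau d).$$
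On $\mathcal O\cap B_2$ we have
$$cd\le\varphi-\psi\le Cd,\qquad|\nabla\psi|\le Ca. \tag{22}$$
Let $K=\overline B_1\cap\{\tau d\ge k_0\}$. For $R\ge k_0\ge2$, define
$$\mathcal I=\|e^\Phi U\|_K,\qquad\mathcal J=\|e^{\tau\psi}U\|_{B_1\cap\{0<\tau d\le R\}},\qquad\mathcal E=\|e^{\tau\varphi}U\|_{\mathcal O\cap(B_2\setminus B_1)}.$$

*Step 2. The region away from the boundary.* Let $W=\tau+\kappa d^{-2}$ and $\ell=(10M/W)^{1/2}$, with $M$ from Proposition 2. Since $\delta\le a$, on $K$ we have
$$\nabla\Phi=\tau\big(e^{x_N}\mathbf e+O(a+\kappa/k_0)\big),\qquad\nabla^2\Phi=(\tau e^{x_N}+\kappa d^{-2})\,\mathbf e\otimes\mathbf e+O(aW).$$
If $a$ and $\kappa/k_0$ are small, then $\mathfrak h\Phi\ge W/10$ and $|\nabla\Phi|+|\nabla^2\Phi|\le10W$. These are the two middle conditions of (11), with $H=100M$. This fixes $\delta_0$.

As a function of $d$, the radius $\ell$ vanishes at $0$ and has derivative at most $(10M/\kappa)^{1/2}$. For $\kappa\ge4000M$, it is therefore $\frac1{10}$-Lipschitz in $X$ and at most $d/20$. Thus $d\ge d(X)/2$ on $B(X,3\ell(X))$, and $K^*\subset\mathcal O\cap B_2$ for large $\tau$. Moreover,
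$$\ell^3\sup_{B(X,3\ell)}|\nabla^3\Phi|\le C\ell^3(\tau+\kappa d^{-3})\le C(\tau^{-1/2}+\kappa^{-1/2}),$$
$$\ell|\nabla\Phi|\ge c\min(\tau^{1/2},\kappa^{-1/2}k_0).$$
Fix $\kappa$ large and then $k_0$ large. Then (11) holds for all sufficiently small $a$ and large $\tau$.

On $K^*$ we have $\tau d\ge1$, hence $\Phi\le\tau\varphi$. On $B_1\cap(K^*\setminus K)$ we have $\tau d<k_0$. Proposition 2 and (22) give
$$\mathcal I\le C_1\mathcal J+\mathcal E, \tag{23}$$
where $C_1=e^{Ck_0}$ does not depend on $R$ or $a$.

*Step 3. The boundary layer.* Take $\chi=e^{\tau\psi}\chi_1(\tau d/R)\chi_2(X)$ in (21). Here $\chi_1,\chi_2$ are fixed cutoffs with values in $[0,1]$. The first equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The second equals $1$ on $B_1$ and has compact support in $B_2$.

The function $\chi U$ vanishes where $x_N-\phi(Z)\ge4R/\tau$. Poincaré's inequality on lines parallel to $\mathbf e$, followed by (21) and (22), gives for $\tau\ge R$
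$$\|\chi U\|_{\mathcal O}\le\frac{12R}\tau\|U\nabla\chi\|_{\mathcal O}\le CRa\|\chi U\|_{\mathcal O}+C\|e^{\tau\psi}U\|_{B_1\cap\{R\le\tau d\le2R\}}+C\mathcal E .$$
Where $R\le\tau d\le2R$, (22) gives $e^{\tau\psi}\le(2R)^\kappa e^{-cR}e^\Phi$. If $CRa\le1/2$, we conclude that
$$\mathcal J\le C_2(2R)^\kappa e^{-cR}\,\mathcal I+C_2\mathcal E, \tag{24}$$
with $C_2$ independent of $R$ and $a$.

*Step 4. Conclusion.* Fix $R$ so that $C_1C_2(2R)^\kappa e^{-cR}\le1/2$. Then fix $a$ small, and then $\delta\le\min(a/32,\delta_0)$ small. Now (23) and (24) give $\mathcal I+\mathcal J\le C\mathcal E$. Hence
$$\|e^{\tau\varphi}U\|_{\mathcal O\cap B_1}\le C\tau^\kappa\mathcal E.$$

We have $\varphi\ge-a/8$ on $B_{a/16}$ and $\varphi\le7$ on $B_2$. On the part of $\mathcal O\cap(B_2\setminus B_1)$ where $x_N\le a/8$, we have $|Z|^2\ge1/2$, and so $\varphi\le-a/4$.

Write $m_0=\|U\|_{B_2\cap\{x_N>a/8\}}$ and $m_1=\|U\|_{\mathcal O\cap B_2}$. We have shown that
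$$\|U\|_{\mathcal O\cap B_{a/16}}\le C\big(e^{9\tau}m_0+e^{-a\tau/16}m_1\big)\qquad(\tau\ge\tau_0).$$
Choose $\tau=\tau_0+\frac1{10}\log(m_1/m_0)$, or let $\tau\to\infty$ if $m_0=0$. ∎

## 5. Proofs of the main results

Adding $\gamma$ to $b$ multiplies $u(t)$ by $e^{-\gamma t}$ and shifts the spectrum by $\gamma$. So we may assume $\mathcal H\ge0$.

### Proof of Theorem A(a)

For $f=\sum_{\lambda_j\le\lambda}f_je_j$, put
$$U(x,y)=\sum_{\lambda_j\le\lambda}f_j\frac{\sinh(\sqrt{\lambda_j}\,y)}{\sqrt{\lambda_j}}e_j(x),$$
where the quotient means $y$ if $\lambda_j=0$. Then $\mathcal LU=0$ in $\Omega\times\mathbb R$, $U(\cdot,0)=0$ and $\partial_yU(\cdot,0)=f$. By orthogonality,
$$\|f\|_{L^2}\le2\|U\|_{\Omega\times(-1,1)},\qquad\mathcal M:=\|U\|_{\Omega\times(-2,2)}\le Ce^{2\sqrt\lambda}\|f\|_{L^2}. \tag{25}$$

We first show that, for each nonempty open $G\subset\Omega\times(-2,2)$,
$$\|U\|_{\Omega\times(-1,1)}\le C\|U\|_G^\theta\,\mathcal M^{1-\theta}, \tag{26}$$
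with $C$ and $\theta>0$ independent of $f$ and $\lambda$. Call a subset of $\Omega\times(-2,2)$ *controlled* if the norm of $U$ on it satisfies such a bound. Since $\theta$ can always be decreased, finite unions of controlled sets are controlled.

Consider the points of $\Omega\times(-2,2)$ that have a controlled neighbourhood. They form a nonempty open set. This set is also relatively closed. To see this, normalize by (4) at a limit point, and apply Lemma 3 repeatedly to concentric balls, starting from a small controlled ball nearby. By connectedness, every compact subset of $\Omega\times(-2,2)$ is controlled.

Now take a point of $\partial\Omega\times[-1,1]$. Choose the rotation in (4) so that the reference hyperplane of the boundary graph becomes $\{x_N=0\}$. The linear map has condition number at most $\Lambda$. Thus, for $c_N\le1/2$, the new boundary is a graph with Lipschitz constant at most $2c_N$. Fix $c_N$ so that this is allowed in Proposition 8.

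Let $\chi$ be Lipschitz with compact support. Since $\chi^2U(\cdot,y)\in\mathcal V$, we may test $\mathcal HU=\partial_y^2U$ with $\chi^2U$ and integrate in $y$. This gives
$$\int_{\Omega\times\mathbb R}\big(\mathcal A\nabla(\chi U)\cdot\nabla(\chi U)+b\chi^2U^2\big)+\int_{\partial\Omega\times\mathbb R}\beta\chi^2U^2=\int_{\Omega\times\mathbb R}U^2\mathcal A\nabla\chi\cdot\nabla\chi .$$
If the support of $\chi$ is small, (2) yields
$$\int\mathcal A\nabla(\chi U)\cdot\nabla(\chi U)\le2\int U^2\mathcal A\nabla\chi\cdot\nabla\chi.$$
This inequality is invariant under (4), and it implies (21) once $|A-I|\le1/2$. By Proposition 8, the boundary point has a neighbourhood whose intersection with $\Omega\times\mathbb R$ is controlled. Compactness of $\overline\Omega\times[-1,1]$ proves (26).

The $\rho$-neighbourhood of $\partial\Omega$ has $\mu$-measure at most $C\Gamma\rho^{s-N+1}$. Fix $\rho$ so that this is at most $1/2$. Cover the rest of $\Omega$ by finitely many images of $Q_0$ under maps (4) with $y_0=0$. Choose these maps so that Proposition 4 applies and the images of $B_3$ lie in $\Omega\times(-2,2)$. The cover does not depend on $\mu$.

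One member of the cover has $\mu$-measure at least a fixed $c>0$. Apply Proposition 4 to the normalized restriction of $\mu$ to it. We get
$$\|U\|_G\le C\|f\|_{L^1(\mu)}^{\theta}\mathcal M^{1-\theta}$$
for one of finitely many fixed open sets $G$. Combining this with (25) and (26), we obtain, for some $\theta'>0$,
$$\|f\|_{L^2}\le Ce^{2\sqrt\lambda}\|f\|_{L^1(\mu)}^{\theta'}\|f\|_{L^2}^{1-\theta'}.$$
This proves (a). ∎

### Proof of Theorem A(b)

We follow [AEWZ]. By (5) and the global form of (2),
$$\|g\|_{L^1(\mu)}\le C\|(1+\mathcal H)^{1/2}g\|_{L^2}\qquad(g\in\mathcal V).$$
Put $m_0=\|u(t)\|_{L^1(\mu)}$ and $m_1=C_3(1+t^{-1/2})\|u_0\|_{L^2}$. For large $C_3$, the spectral theorem shows that $m_0\le m_1$. It also shows that the part of $u(t)$ with eigenvalues above $\lambda$ has $L^2$ and $L^1(\mu)$ norms at most $e^{-\lambda t/2}m_1$.

Applying (a) to the remaining part gives
$$\|u(t)\|_{L^2}\le Ce^{C\sqrt\lambda}\big(m_0+e^{-\lambda t/2}m_1\big)\qquad(\lambda\ge0).$$
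If $m_0=0$, let $\lambda\to\infty$. Otherwise choose $\lambda$ with $e^{\lambda t/2}=m_1/m_0$, and use
$$C\sqrt\lambda\le\frac{(1-\sigma)\lambda t}2+\frac{C^2}{2(1-\sigma)t}.$$
This gives $\|u(t)\|_{L^2}\le Ce^{C/((1-\sigma)t)}m_0^\sigma m_1^{1-\sigma}$. Since $1+t^{-1/2}\le2e^{1/t}$, part (b) follows. ∎

### Proof of Corollary B

We use the telescoping argument of [Mi, PW, AEWZ]. Put $F(t)=\|u(t)\|_{L^1(\mu)}$. Part (b) with $\sigma=1/2$ gives, for $0\le t'<t$ and $\varepsilon>0$,
$$\|u(t)\|_{L^2}\le\varepsilon\|u(t')\|_{L^2}+C\varepsilon^{-1}e^{C/(t-t')}F(t). \tag{27}$$

Let $t_*\in(0,T)$ be a density point of $E$. Put $z=\sqrt{2/3}$ and $t_j=t_*+hz^j$. For small $h$ we have $t_0\le T$, and each set $E_j=E\cap(t_{j+1},t_j)$ has measure at least $(t_j-t_{j+1})/2$.

Put $a_j=\|u(t_j)\|_{L^2}$. Average (27) over $t\in E_j$ with $t'=t_{j+2}$. Since $\|u(t)\|_{L^2}$ is nonincreasing,
$$a_j\le\varepsilon a_{j+2}+\varepsilon^{-1}e^{Lz^{-j}}\int_{E_j}F,\qquad L=C(1+1/h).$$
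Choose $\varepsilon=e^{-Lz^{-j}}$. Because $2z^{-2}=3$, we obtain
$$e^{-2Lz^{-j}}a_j-e^{-2Lz^{-j-2}}a_{j+2}\le\int_{E_j}F .$$
Summing over even $j$ gives $\|u(T)\|_{L^2}\le a_0\le e^{2L}\int_EF$. For $E=(0,T)$, take $t_*=0$ and $h=T$.

For the second inequality, let $\mathcal D_t$ be the time slices of $\mathcal D$. The set $E=\{t:|\mathcal D_t|\ge|\mathcal D|/(2T)\}$ has positive measure. For $t\in E$, normalized Lebesgue measure on $\mathcal D_t$ satisfies (3) with $s=N$ and a uniform $\Gamma$. So (27) holds for $t\in E$ with $F(t)=\int_{\mathcal D_t}|u(t)|\,dx$, and the same argument applies. ∎
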